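# RIGIDITY AND CLASSIFICATION OF THE HT FACTORS $L(\mathbb Z^2\rtimes\Gamma)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the II$_1$ factors $L(\mathbb Z^2\rtimes\Gamma)$, for $\Gamma\subset GL(2,\mathbb Z)$ non-amenable, are classified up to stable isomorphism by the conjugacy class of $\Gamma$, and we calculate their fundamental and outer automorphism groups. We also determine all groups that give rise to these factors. In particular, $\mathbb Z^2\rtimes\mathbb F_n$ is W\*-superrigid for every embedding $\mathbb F_n\subset GL(2,\mathbb Z)$, $2\le n\le\infty$, while exactly two groups have the factor $L(\mathbb Z^2\rtimes SL(2,\mathbb Z))$. The main step shows that all stable orbit equivalences between $\Gamma\curvearrowright\mathbb T^2$ and algebraic actions are affine.

---

Let $\Gamma\subset GL(2,\mathbb Z)$ be a non-amenable group. Its linear action on $X=\mathbb R^2/\mathbb Z^2$ is free and ergodic. We denote by $\mathcal R_\Gamma$ its orbit equivalence relation and put
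$$M(\Gamma)=L^\infty(X)\rtimes\Gamma=L(\mathbb Z^2\rtimes\Gamma),$$
where $\mathbb Z^2=\hat X$ carries the dual action. By ([Bu], [P1]), $L^\infty(X)$ is an *HT Cartan subalgebra* of $M(\Gamma)$. As in ([P2]), this means that the inclusion is rigid and that $M(\Gamma)$ has the property H relative to $L^\infty(X)$.

Popa proved that HT Cartan subalgebras are unique up to unitary conjugacy (6.2 in [P1]), and that the same holds for torsion free HT cores ([P2]). These theorems turn the classification of the factors into a problem about actions. Popa noted in (Remark 2° of [P2]) that this second problem is what prevents a calculation of the symmetry groups. The classification in terms of the embedding $\Gamma\subset SL(2,\mathbb Z)$ was asked for in ([NPS]).

For the factors $M(\Gamma)$, Gaboriau's $\ell^2$-Betti numbers ([G]) recover the rank of a free group $\Gamma$, and show that the fundamental group is trivial when $\Gamma$ is finitely generated. Rigidity shows that $\mathrm{Out}(\mathcal R_\Gamma)$ is countable ([P1]). Hayashi described the automorphisms of $M(SL(2,\mathbb Z))$ that preserve $L(SL(2,\mathbb Z))$ ([H]). To our knowledge, it was not known whether $\mathrm{Out}(\mathcal R_{SL(2,\mathbb Z)})$ is finite.

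In dimension at least 3, Furman determined the orbit equivalences of lattice actions on tori by means of cocycle superrigidity ([F1], [F2]). That tool is unavailable here, because $\mathcal R_\Gamma$ is treeable. Ioana obtained orbit equivalence rigidity for certain actions of free groups ([I2]), using the compact group of translations that commutes with those actions. Our actions have no such symmetries.

In this paper we solve the orbit equivalence problem for $\Gamma\curvearrowright X$, within the following class of actions.

**Definition.** An *algebraic action* is an action $Q\curvearrowright K$ of a countable group by automorphisms of a compact metrizable abelian group, endowed with its Haar measure. Assume it is free and ergodic. A *stable orbit equivalence* with $\Gamma\curvearrowright X$ is a nonsingular isomorphism $\theta_0:K_0\to X_0$ between non-null subsets such that $\theta_0(Qk\cap K_0)=\Gamma\theta_0(k)\cap X_0$ for a.e. $k\in K_0$. It scales the measure by a constant, its *compression constant*.

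**Example 1.** Any non-amenable $\Gamma'\subset GL(2,\mathbb Z)$ gives a free ergodic algebraic action on $X$. For $n\ge2$, the matrices $\left(\begin{smallmatrix}1&n\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\n&1\end{smallmatrix}\right)$ generate a copy $\Gamma_n$ of $\mathbb F_2$. The factors $M(\Gamma_n)$ all have the same Betti numbers. The groups $\Gamma_n$ are not conjugate, since $\Gamma_n$ fixes exactly $n^2$ points of $X$.

**Example 2.** If $H$ is a normal abelian subgroup of an ICC group $\Lambda$ and $L(H)$ is maximal abelian in $L(\Lambda)$, then $L(H)$ is a Cartan subalgebra. Its equivalence relation comes from the free ergodic algebraic action $\Lambda/H\curvearrowright\hat H$.

We write $X^\Gamma$ for the finite group of points fixed by $\Gamma$, and $N(\Gamma)$ for the normalizer of $\Gamma$ in $GL(2,\mathbb Z)$. Our main result requires no integrability of the orbit equivalence and no assumption on the group $Q$.

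**Theorem.** *Let $\Gamma\subset GL(2,\mathbb Z)$ be non-amenable and let $\theta_0$ be a stable orbit equivalence from a free ergodic algebraic action $Q\curvearrowright K$ to $\Gamma\curvearrowright X$. Then there exist an isomorphism $\rho:Q\to\Gamma$, an isomorphism of compact groups $\alpha:K\to X$ and a point $x_0\in X^\Gamma$ such that*
$$\alpha(qk)=\rho(q)\alpha(k),\qquad \theta_0(k)\in\Gamma(\alpha(k)+x_0)\quad\text{a.e.}$$
*In particular, the compression constant is $1$.*

**Corollary 1.** *Let $\Gamma,\Gamma'\subset GL(2,\mathbb Z)$ be non-amenable. Then $M(\Gamma')\simeq M(\Gamma)^t$ if and only if $t=1$ and $\Gamma,\Gamma'$ are conjugate in $GL(2,\mathbb Z)$. Thus $M(\Gamma)$ has trivial fundamental group. Moreover,*
$$\mathrm{Out}(\mathcal R_\Gamma)=X^\Gamma\rtimes(N(\Gamma)/\Gamma),\qquad \mathrm{Out}(M(\Gamma))=\mathrm H^1(\mathcal R_\Gamma,\mathbb T)\rtimes\mathrm{Out}(\mathcal R_\Gamma).$$

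So $\mathrm{Out}(\mathcal R_\Gamma)$ has order 2 for $\Gamma=SL(2,\mathbb Z)$ and is trivial for $\Gamma=GL(2,\mathbb Z)$. The factors $M(\Gamma_n)$ of Example 1 are mutually non-isomorphic. The Corollary also classifies the rational rotation HT factors, since the one associated with a primitive $n$-th root of unity is $M(\Gamma)^n$ (5.2.1 in [P1]).

Recall that a group $G$ is *W\*-superrigid* if $L(\Lambda)\simeq L(G)$ forces $\Lambda\simeq G$. The first examples were generalized wreath products ([IPV]). Examples with property (T) were found in ([CIOS]), and property (T) lattices are treated in the preprint ([OA2]). On the other hand, the preprint ([OA1]) shows that $L(\mathbb F_n)$ does not even remember $n$.

**Corollary 2.** *Let $\Gamma\subset GL(2,\mathbb Z)$ be non-amenable and let $\Lambda$ be any countable group. Then $L(\Lambda)\simeq M(\Gamma)^t$ if and only if $t=1$ and there is an extension*
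$$1\to\mathbb Z^2\to\Lambda\to\Gamma\to1$$
*inducing the given action of $\Gamma$ on $\mathbb Z^2$. In particular, $\mathbb Z^2\rtimes\Gamma$ is W\*-superrigid whenever $\Gamma$ is torsion free. For $\Gamma=SL(2,\mathbb Z)$ there are exactly two such groups $\Lambda$, up to isomorphism.*

The idea of the proof is to magnify an orbit equivalence around a typical point. Since $\Gamma$ acts recurrently on small displacements, small segments in many fixed directions must be sent to segments in asymptotically fixed directions. Three directions are enough to force the magnified maps to become linear. Repeating this argument shows that the linear part takes countably many values, and then that the map is exactly affine on each of countably many pieces.

Magnification is a familiar tool in proofs of Mostow rigidity (see [T]). Ioana used pairs of nearby points of $X$ to prove that the non-amenable ergodic subrelations of $\mathcal R_{SL(2,\mathbb Z)}$ are rigid ([I1]). The argument with triples in Lemma 1 is due to Adams ([A], see also [MS]).

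We need five lemmas, and first fix some notation. Let $\mathbb P$ be the real projective line, and write $[v]$ for the line spanned by a vector $v\neq0$. Being discrete and non-amenable, $\Gamma$ preserves no probability measure on $\mathbb P$. Choose a symmetric probability measure $\mu$ of full support on $\Gamma$, with $\sum_g\mu(g)\log\|g\|<\infty$. We use the following known facts.

- By Kesten's theorem, there is $r<1$ with $\mu^{*n}(g)\le r^n$ for all $g$ and $n$.
- By Furstenberg's theorem (Chapter II of [BL]), $\mathbb P$ has a unique $\mu$-stationary probability measure $\nu$. It has no atoms, and $(\mathbb P,\nu)$ is a quotient of the Poisson boundary.
- By Kaimanovich's double ergodicity theorem ([K]), $\Gamma\curvearrowright Z\times(\mathbb P,\nu)^2$ is therefore ergodic for every ergodic probability measure preserving (p.m.p.) action $\Gamma\curvearrowright Z$.

Define a measure $m$ on $\mathbb R^2$ by
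$$\int f\,dm=\int_{\mathbb P}\int_{\mathbb R}f(te_\xi)\,\frac{dt}{|t|}\,d\nu(\xi),$$
where $e_\xi\in\xi$ is a unit vector. It is $\mu$-stationary, quasi-invariant under $\Gamma$ and invariant under dilations. In statements holding "almost everywhere", the variable $v\in\mathbb R^2$ always refers to $m$, the variables $u,u'\in\mathbb R^2$ to Lebesgue measure, and $\xi,\xi'$ to $\nu$. Convergence in measure refers to any equivalent probability measure.

We call a cocycle $c:\Gamma\times Z\to GL(2,\mathbb Z)$ *finite-to-one* if there is $d<\infty$ such that $g\mapsto c(g,z)$ is at most $d$-to-one for a.e. $z$.

**Lemma 1.** *Let $\Gamma\curvearrowright Z$ be an ergodic p.m.p. action and $c$ a finite-to-one cocycle. Let $\sigma:Z\times\mathbb R^2\to\mathrm{Prob}(\mathbb P)$ be measurable, with $\sigma(gz,gv)=c(g,z)\sigma(z,v)$ a.e. Then $\sigma(z,v)$ is a.e. the Dirac mass at a point $\phi(z,[v])$, and $\phi(z,\xi)\ne\phi(z,\xi')$ a.e. If $c(g,z)=g$, then $\phi(z,\xi)=\xi$.*

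*Proof.* Let $\Omega$ be either $Z\times(\mathbb R^2,m)$ or $Z\times(\mathbb P,\nu)^2$. We make three observations.

(i) *If $h:\Omega\to[0,1]$ is measurable and $\sum_gh(g\omega)\le C$ a.e., then $h=0$ a.e.*

The second space is ergodic and non-atomic. So the set $\{h>\varepsilon\}$, which meets almost every orbit in a finite set, is null.

For the first space, we may assume that $h$ is supported in $\{1\le|v|\le2\}$. By stationarity,
$$\int h=\sum_g\mu^{*n}(g)\int h\circ g.$$
If $\log\|g\|\le n^2$, then $h\circ g$ is supported in $\{e^{-n^2}\le|v|\le2e^{n^2}\}$. These terms therefore contribute at most $Cr^n(4n^2+2)$. For every $g$ we have $\int h\circ g\le2\log2$, so the other terms contribute $O(1/n)$ by Markov's inequality. Letting $n\to\infty$ proves (i).

(ii) *Every $c$-equivariant measurable family $(\zeta_\omega)_{\omega\in\Omega}$ of measures of mass at most $1$ on the space of distinct triples in $\mathbb P$ vanishes a.e.*

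The group $GL(2,\mathbb Z)$ acts properly on this space, so the translates of a compact subset $C$ have bounded multiplicity. As $c$ is finite-to-one, (i) applies to $h(\omega)=\zeta_\omega(C)$.

(iii) *There is no measurable $c$-equivariant map $S$ from $Z$ to the non-empty finite subsets of $\mathbb P$.*

The action of $GL(2,\mathbb Z)$ on $\mathbb P$ is topologically amenable (5.4.1 in [BO]). Thus there are Borel maps $p_n:\mathbb P\to\mathrm{Prob}(GL(2,\mathbb Z))$ with $\sup_\xi\|\gamma p_n(\xi)-p_n(\gamma\xi)\|_1\to0$ for every $\gamma$. Given $S$, average $p_n$ over $S(z)$ and take square roots. This gives almost invariant unit vectors in $L^2(Z\times GL(2,\mathbb Z))$, for the action $g(z,\gamma)=(gz,c(g,z)\gamma)$. But the vectors $f\otimes\delta_\gamma$, $f\in L^\infty(Z)$, have summable coefficients, since $c$ is finite-to-one. So this representation is contained in a multiple of the regular one, contradicting non-amenability.

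Now let
$$\bar\sigma(z,\xi)=\tfrac12\int_{\mathbb R}\sigma(z,te_\xi)e^{-|t|}\,dt.$$
For fixed non-zero $t_1,t_2,t_3$, the family $\sigma(z,t_1v)\otimes\sigma(z,t_2v)\otimes\sigma(z,t_3v)$ is equivariant. By (ii), it gives no mass to distinct triples. Integrating over the $t_i$ shows that the support $S(z,\xi)$ of $\bar\sigma(z,\xi)$ has at most two points. The measure class of $\bar\sigma$ is equivariant, hence so is $S$. By ergodicity, $|S|$ is constant.

By (ii) again, $|S(z,\xi)\cup S(z,\xi')|\le2$ a.e. The invariant set $\{S(z,\xi)=S(z,\xi')\}$ is not conull by (iii), so it is null. Hence $S(z,\xi)$ is a single point $\phi(z,\xi)$, with the stated properties. For the last assertion, apply the result to $\frac12(\sigma(z,v)+\delta_{[v]})$. $\square$

We will use Lemma 1 together with weak\* compactness. Let $F_n$ be measurable maps from $Z\times(\mathbb R^2,m)$ to a compact metrizable $GL(2,\mathbb Z)$-space. A subsequence of the families $\delta_{F_n(z,v)}$ converges weak\* to a measurable family of probability measures, which we call a *limit distribution*. It is equivariant if, for each $g$, the equality $F_n(gz,gv)=c(g,z)F_n(z,v)$ holds outside sets tending to $0$ in measure. If it equals $\delta_F$, then $F_n\to F$ in measure along the subsequence.

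The second lemma is an asymptotic form of the classical fact that a measurable map preserving three families of parallel lines is affine.

**Lemma 2.** *Let $\xi_1,\xi_2,\xi_3$ be distinct lines in $\mathbb R^2$, let $\eta_1,\eta_2,\eta_3$ be distinct lines in a Euclidean space $E$, and let $W_n:\mathbb R^2\to E$ be Borel maps. Assume that for each $i$ and Lebesgue a.e. $(u,w)\in\mathbb R^2\times\xi_i$, the vectors $W_n(u+w)-W_n(u)$ are non-zero and*
$$[W_n(u+w)-W_n(u)]\to\eta_i.$$
*Then there are a linear map $T:\mathbb R^2\to E$ with $T\xi_i=\eta_i$ and real numbers $r_n\neq0$ such that $(W_n(u)-W_n(u'))/r_n\to T(u-u')$ a.e.*

*Proof.* Choose non-zero $e_i\in\xi_i$ with $e_3=e_1+e_2$. Move the origin to a generic point and subtract constants. We may then assume that $W_n(0)=0$ and that, for a.e. $(t,t')$, the hypothesis applies to all segments used below. Note that if $[A_n]$ and $[B_n]$ tend to distinct lines, then $|A_n|+|B_n|=O(|A_n\pm B_n|)$.

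The triangle $0,te_1,te_3$ shows that $\eta_3\subset\eta_1+\eta_2$. Choose non-zero $f_i\in\eta_i$ with $f_3=f_1+f_2$, and set $Te_i=f_i$. Write $W_n(te_3)=a_n(t)(f_3+o(1))$, with $a_n$ real, measurable and a.e. non-zero. The triangles $0,te_i,te_3$ give $W_n(te_i)=a_n(t)(f_i+o(1))$ for $i=1,2$. The parallelogram with sides $te_1,t'e_2$ then gives
$$W_n(te_1+t'e_2)=a_n(t)f_1+a_n(t')f_2+o(|a_n(t)|+|a_n(t')|).\tag{1}$$
Applying the hypothesis to the segment from $te_1$ to $te_1+t'e_3=(t+t')e_1+t'e_2$, we get for a.e. $(t,t')$
$$a_n(t+t')-a_n(t)-a_n(t')=o\big(|a_n(t+t')|+|a_n(t)|+|a_n(t')|\big).\tag{2}$$

Choose $R_n>0$ so that, inside $[0,1]$, the set $\{|a_n|\le R_n\}$ has measure at least $0.9$ and the set $\{|a_n|\ge R_n\}$ has measure at least $0.1$. Put $b_n=a_n/R_n$ and $q=\limsup_n|b_n|$.

Fix a generic $t\in[0,\frac12]$. The set of $t'\in[0,\frac12]$ with $|b_n(t')|\le1$ and $|b_n(t+t')|\le1$ has measure at least $0.3$. For all large $n$ it therefore contains a point at which the relative error in (2) is at most $\frac12$. This gives $|b_n(t)|\le6$. So $q\le6$ a.e. on $[0,\frac12]$. By (2), each of $q(t),q(t'),q(t+t')$ is a.e. at most the sum of the other two. Hence $q$ is essentially bounded on bounded intervals, and
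$$b_n(t+t')-b_n(t)-b_n(t')\to0\quad\text{a.e.}$$

Let $\tilde b_n=b_n1_{\{|b_n|\le q+1\}}$. At almost every point it equals $b_n$ for large $n$. Put
$$h_n(t)=\int_0^1\big(\tilde b_n(t+t')-\tilde b_n(t')\big)\,dt'.$$
By dominated convergence, $b_n-h_n\to0$ a.e. The $h_n$ vanish at $0$ and are uniformly Lipschitz on bounded intervals. Each of their limit points is additive, hence linear. Thus $b_n(t)-h_n(1)t\to0$ a.e. The choice of $R_n$ forces $\liminf|h_n(1)|\ge1$. With $r_n=R_nh_n(1)$ for large $n$, we get $a_n(t)/r_n\to t$ a.e., and (1) ends the proof. $\square$

For the next three lemmas we fix an ergodic *skew product*
$$Z=X\times Y,\qquad g(x,y)=(gx,\beta(g,x)y),$$
where $\beta$ is a cocycle into a countable group of p.m.p. transformations of a standard probability space $Y$. For $z=(x,y)$, write $z+u=(x+u,y)$ and $\partial_uf(z)=f(z+u)-f(z)$.

Let $f:Z\to E$ be a Borel map into a Euclidean space. We call $f$ a *step map* if, for a.e. $y$, the map $f(\cdot,y)$ takes countably many values outside a null set. We call $f$ *diffuse* if, for a.e. $y$, all level sets of $f(\cdot,y)$ are null. We call $f$ *quasi-equivariant, with linear part $c$*, if
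$$f(gz)=c(g,z)f(z)+b(g,z)\quad\text{a.e.},$$
where $c(g,\cdot):Z\to\mathrm{End}(E)$ and $b(g,\cdot):Z\to E$ are step maps. For instance, let $\kappa(z)=\kappa(x)\in[0,1)^2$ be the representative of $x$. Then $\kappa$ is quasi-equivariant with linear part $g$.

We record four elementary properties.

(a) If $f$ is a step map, then so is $f\circ g$, because $\beta$ takes countably many values. Also, the measure of $\{\partial_uf\ne0\}$ tends to $0$ as $u\to0$.

(b) A quasi-equivariant map is either a step map or diffuse. Indeed, let $Z_0$ be the union over $y$ of the non-null level sets of $f(\cdot,y)$. Up to null sets, it is the largest set for which $1_{Z_0}f$ is a step map. By (a), $1_{gZ_0}f$ is a step map too. So $Z_0$ is invariant, hence null or conull.

(c) If $f$ is quasi-equivariant and $g\in\Gamma$, then
$$\partial_{gu}f(gz)=c(g,z)\,\partial_uf(z)$$
outside a set of $z$ whose measure tends to $0$ as $u\to0$. Indeed, this holds as soon as $\beta(g,\cdot)$, $c(g,\cdot)$ and $b(g,\cdot)$ agree at $z$ and $z+u$.

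(d) If $f$ is diffuse, then $\partial_vf(z)\ne0$ for a.e. $(z,v)$. Otherwise $f(z+v)=f(z+v')$ on a non-null subset of $Z\times(\mathbb R^2,m)^2$. Since $\nu$ has no atoms, $v-v'$ is distributed absolutely continuously with respect to Lebesgue measure. This contradicts diffuseness.

**Lemma 3.** *Let $f_n:Z\to E$ be diffuse maps, indexed by an infinite subset of $\mathbb N$. Assume that $[\partial_{v/n}f_n(z)]\to\eta(z,[v])$ in measure, where $\eta(z,\xi)\ne\eta(z,\xi')$ a.e. Then there are distinct lines $\xi_1,\xi_2,\xi_3$, a measurable family of linear maps $T(z):\mathbb R^2\to E$ with $T(z)\xi_i=\eta(z,\xi_i)$, and measurable $r_n:Z\to\mathbb R\setminus\{0\}$ such that, along a subsequence,*
$$\frac{f_n(z+u/n)-f_n(z+u'/n)}{r_n(z)}\to T(z)(u-u')\quad\text{for a.e. }(z,u,u').\tag{3}$$
*The maps $T(z)$ are injective.*

*Proof.* Translations preserve the measure of $Z$ and are continuous for convergence in measure. So $[\partial_{v/n}f_n(z+u/n)]\to\eta(z,[v])$ in measure in the variables $(z,u,v)$. Pass to a subsequence converging a.e. By Fubini's theorem and (d), we can fix $\xi_1,\xi_2,\xi_3$ such that, for a.e. $z$, Lemma 2 applies to $W_n(u)=f_n(z+u/n)$ and $\eta_i=\eta(z,\xi_i)$.

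The map $T(z)$ is injective and is determined up to a scalar by these three lines, so it can be chosen measurably. For a fixed generic pair $(u,u')$, take $r_n(z)$ to be the coefficient of $T(z)(u-u')$ in the orthogonal projection of the numerator of (3) onto that vector, replacing zero values by $1$. This choice is measurable, and is asymptotically equivalent to the one given by Lemma 2. $\square$

**Lemma 4.** *Let $T:Z\to GL(2,\mathbb R)$ be measurable with $|\det T|=1$. If $T(gz)g=c(g,z)T(z)$, where each $c(g,\cdot)$ is a step map, then $T$ is a step map.*

*Proof.* As a map into $M_2(\mathbb R)$, $T$ is quasi-equivariant. By (b), it suffices to show that it is not diffuse. Assume it is, and put $J_u(z)=T(z)^{-1}\partial_uT(z)$. By (c), $J_{gu}(gz)=gJ_u(z)g^{-1}$ outside a set whose measure tends to $0$ with $u$. So a limit distribution $\sigma$ of the lines $[J_{v/n}(z)]$ is equivariant for $\mathrm{Ad}\,g$.

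We have $J_u\to0$ in measure as $u\to0$, and $\det(1+J_u)=\pm1$. Thus $\mathrm{tr}\,J_u=-\det J_u$ when $J_u$ is small. It follows that $\sigma$ is carried by the lines of traceless matrices.

To such a line $[J]$ we associate a probability measure on $\mathbb P$. If $J$ has real eigenlines, take the uniform measure on them. Otherwise take the unique measure invariant under $\exp(\mathbb RJ)$. This assignment is Borel and equivariant. It gives $\delta_\xi$ exactly when $[J]$ is the line $\mathfrak n_\xi$ of nilpotent matrices with kernel $\xi$. By Lemma 1, its average with respect to $\sigma(z,v)$ is $\delta_{[v]}$. Hence $\sigma(z,v)$ is the Dirac mass at $\mathfrak n_{[v]}$.

Thus $[\partial_{v/n}T(z)]\to T(z)\mathfrak n_{[v]}$ in measure along a subsequence. By Lemma 3, three distinct lines $\mathfrak n_{\xi_i}$ lie in one plane. This is impossible, since they are three points of the non-degenerate conic $\{\det=0\}$ in the projective plane of traceless matrices. $\square$

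Recall that a p.m.p. action is *strongly ergodic* if every uniformly bounded, asymptotically invariant sequence of functions is asymptotically constant in $L^2$. This property is invariant under stable orbit equivalence.

**Lemma 5.** *Assume that $\Gamma\curvearrowright Z$ is strongly ergodic. Let $f:Z\to\mathbb R^2$ be diffuse and quasi-equivariant, with linear part a finite-to-one cocycle $c$ into $GL(2,\mathbb Z)$. Then $f=D\kappa+b$, where $D$ and $b$ are step maps and $|\det D|$ is a non-zero constant.*

*Proof.* Consider first any sequence of diffuse maps $f_n:Z\to\mathbb R^2$ satisfying (c) for a finite-to-one cocycle $c$, with exceptional sets independent of $n$. By Lemma 1, applied to a limit distribution of $[\partial_{v/n}f_n(z)]$, the hypothesis of Lemma 3 holds along a subsequence. We obtain (3), and we normalize so that $|\det T|=1$.

Compare (3) at $(z,u,u')$ and at $(gz,gu,gu')$. By (c), the second numerator is $c(g,z)$ times the first, outside sets tending to $0$ in measure. Therefore
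$$\frac{r_n(gz)}{r_n(z)}\to\epsilon(g,z)\ \text{ in measure},\qquad \epsilon(g,z)T(gz)g=c(g,z)T(z),\tag{4}$$
for some scalar function $\epsilon$. Taking determinants gives $\epsilon=\pm1$.

We apply this twice. First take $f_n=f$, and let $s_n$ be the sign of $r_n$. By (4), the functions $s_ns_{n'}$ are asymptotically invariant as $n,n'\to\infty$. By strong ergodicity, $|\int s_ns_{n'}|\to1$. So, after multiplication by constant signs, a subsequence of $s_n$ converges in $L^2$ to some $s:Z\to\{\pm1\}$, and $\epsilon(g,z)=s(gz)s(z)$. Replacing $T$ by $sT$, we get $T(gz)g=c(g,z)T(z)$. By Lemma 4, $T$ is a step map. Hence $f'=T^{-1}f$ is quasi-equivariant with linear part $g$.

We claim that $f'-\lambda\kappa$ is a step map for some $\lambda\in\mathbb R$. If not, all these maps are diffuse, by (b). Let $\lambda_n$ be a median of the function
$$\ell_n(z,u,u')=n\,\frac{\langle f'(z+u/n)-f'(z+u'/n),\,u-u'\rangle}{|u-u'|^2}$$
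on the probability space $Z\times[0,1]^2\times[0,1]^2$. The maps $f_n=f'-\lambda_n\kappa$ satisfy (c) for the cocycle $g$ wherever $f'$ and $\kappa$ do, so the first paragraph applies to them. By the last assertion of Lemma 1, the linear map in (3) now fixes three lines, and we can take it to be the identity.

Then (4) shows that the sign of $r_n$ is asymptotically invariant, hence asymptotically constant. With probability tending to $1$ we have $\kappa(z+u/n)-\kappa(z+u'/n)=(u-u')/n$. So by (3), with probability tending to $1$, the number $\ell_n-\lambda_n$ is non-zero and has the sign of $r_n(z)$. This contradicts the choice of $\lambda_n$ as a median, and proves the claim.

Thus $f=\lambda T\kappa+b$ with $b$ a step map. Since $f$ is diffuse, $\lambda\ne0$. $\square$

*Proof of the Theorem.* Since $Q\curvearrowright K$ is ergodic, all non-trivial characters of $K$ have infinite orbits. So the diagonal actions on $K^2$ and $K^3$ are ergodic as well.

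By ergodicity, we can cut $K$ into finitely many pieces, one of them $K_0$, and move each piece injectively into $K_0$ along orbits. This extends $\theta_0$ to a nonsingular map $\theta:K\to X$ with fibers of bounded size, such that a.e. $\theta(k')\in\Gamma\theta(k)$ if and only if $k'\in Qk$. Extend $\theta_0^{-1}$ to $\psi:X\to K$ in the same way. Freeness gives cocycles
$$\theta(qk)=\gamma(q,k)\theta(k),\qquad\psi(gx)=\beta(g,x)\psi(x),$$
both boundedly finite-to-one in the group variable. Let $Z=X\times K$ be the skew product defined by $\beta$.

*Step 1: the action $\Gamma\curvearrowright Z$ is strongly ergodic.* The map $\psi\times\mathrm{id}$ restricts to a stable orbit equivalence with $Q\curvearrowright K^2$, so it suffices to treat the latter action. We adapt the argument at infinity in $\mathbb Z^2$ used in ([Bu], [O]).

Let $F_n\in L^\infty(K^2)$ be bounded and asymptotically invariant. Then $f_n=F_n\circ(\psi\times\mathrm{id})$ is asymptotically invariant on $Z$. Fix a free ultrafilter $\omega$. For bounded sequences $p,p'$ in $L^\infty(Z)$ and $\varphi\in C(\mathbb P)$, put
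$$B_\varphi(p,p')=\lim_{I}\ \lim_{n\to\omega}\sum_{j\in\mathbb Z^2\setminus I}\varphi([j])\,\langle\hat p_n(j),\hat p'_n(j)\rangle.$$
Here $I$ increases through the finite subsets of $\mathbb Z^2$ containing $0$, and $\hat p_n(j)\in L^2(K)$ are the Fourier coefficients in the variable $x$.

Since $\varphi([j+j_0])-\varphi([j])\to0$ as $j\to\infty$, we have $B_\varphi(ap,p')=B_\varphi(p,\bar ap')$ for every character $a$ of $X$. By $L^2$-approximation this holds for all $a\in L^\infty(X)$. Consequently,
$$B_\varphi(p,p)=\sum_iB_\varphi(1_{E_i}p,1_{E_i}p)$$
for any countable measurable partition $(E_i)$ of $X$. Also, $B_\varphi$ is unchanged when a fixed element of $Q$ acts on the variable $y$. Using the partition by the values of $\beta(g,\cdot)$, we obtain
$$B_\varphi(f,f)=B_\varphi(f\circ g,f\circ g)=B_{\varphi\circ g^{\mathsf T}}(f,f).$$
So $\varphi\mapsto B_\varphi(f,f)$ is a finite measure on $\mathbb P$ invariant under the transpose of $\Gamma$, and it must vanish.

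Thus the sequence $G_n=1_{K_0\times K}F_n$ has the following property: for each $\varepsilon>0$ there is a finite dimensional $V\subset L^2(K)$ with $\lim_\omega\mathrm{dist}(G_n,V\otimes L^2(K))<\varepsilon$. By asymptotic invariance, so does $1_{E\times K}F_n$ for any measurable $E\subset qK_0$. The sets $qK_0$ cover $K$, so $F_n$ has this property too. The same argument applies with the two variables exchanged. Hence $F_n$ converges in $L^2$ along $\omega$. The limit is invariant, therefore constant.

*Step 2: the translations of $K$ are piecewise affine in the chart $\tilde\theta=\kappa\circ\theta$.* The map $f(x,y)=\tilde\theta(\psi(x)+y)$ is diffuse. It is quasi-equivariant, with linear part the finite-to-one cocycle $\gamma(\beta(g,x),\psi(x)+y)$. By Lemma 5, for a.e. $(k,y)\in K_0\times K$,
$$\tilde\theta(k+y)=D(k,y)\tilde\theta(k)+b(k,y).\tag{5}$$
Here $D$ and $b$ are measurable and countably valued in $k$ for a.e. $y$, and $|\det D|$ is a non-zero constant. Applying (5) at $(qk,qy)$ extends it to $k\in q^{-1}K_0$, and so to all of $K$.

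The preimage of a line under $\tilde\theta$ is null, so these properties determine $D$ uniquely. Uniqueness gives, almost everywhere,
$$D(k,y+y')=D(k+y,y')D(k,y),\qquad D(qk,qy)\gamma(q,k)=\gamma(q,k+y)D(k,y).$$
The first identity shows that $|\det D|=1$. It also shows that $D(k,y)=h(k+y)h(k)^{-1}$, where $h(k)=D(k_1,k-k_1)$ for a generic $k_1$. The second identity then says that
$$\rho(q)=h(qk)^{-1}\gamma(q,k)h(k)\tag{6}$$
is a.e. independent of $k$. So $\rho:Q\to GL(2,\mathbb R)$ is a homomorphism.

*Step 3: the affine isomorphism.* Define $a(x)\in\Gamma$ by $\theta(\psi(x))=a(x)x$, and put $T(x)=h(\psi(x))^{-1}a(x)$. Since $\gamma(\beta(g,x),\psi(x))=a(gx)ga(x)^{-1}$, formula (6) gives
$$T(gx)g=\rho(\beta(g,x))T(x).$$
By Lemma 4, with $Y$ a point, $T$ is countably valued. Hence $h$ is countably valued on $K_0$, and by (6) on $K$.

The set $\{(k,k'):\Gamma h(k)=\Gamma h(k')\}$ is therefore non-null. It is invariant by (6), so it is conull. After multiplying $h$ on the right by a constant, we may assume that $h$, and with it $\rho$, takes values in $\Gamma$.

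Put $\theta_1(k)=h(k)^{-1}\theta(k)\in X$. Then $\theta_1(qk)=\rho(q)\theta_1(k)$. By (5), $F(k,y)=\theta_1(k+y)-\theta_1(k)$ is countably valued in $k$ for a.e. $y$. So the invariant subset $\{F(k,y)=F(k',y)\}$ of $K^3$ is non-null, hence conull. It follows that for each character $\chi$ of $X$, the function $\chi\circ\theta_1$ is an eigenfunction of all translations, thus a multiple of a character of $K$. Therefore $\theta_1=\alpha+x_0$ a.e., for a continuous homomorphism $\alpha$ and some $x_0\in X$.

By nonsingularity, the image of $\alpha$ is non-null, so $\alpha$ is onto. If $\alpha(k_0)=0$, then $k+k_0\in Qk$ for a.e. $k$. So for some $q$ we have $qk-k=k_0$ on a non-null set. The fixed subgroup of $q$ is then non-null, and freeness gives $q=e$ and $k_0=0$. Thus $\alpha$ is an isomorphism.

Now $\theta_1$ is an equivariant orbit equivalence of free actions, so $\rho$ is bijective. Equivariance at $k=0$ gives $x_0\in X^\Gamma$. Finally, $\theta_0\circ\theta_1^{-1}$ is a partial isomorphism with graph in $\mathcal R_\Gamma$, so it preserves the measure. $\square$

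*Proof of Corollary 1.* By the uniqueness of HT Cartan subalgebras (6.2 in [P1]) and by ([FM]), an isomorphism $M(\Gamma')\simeq M(\Gamma)^t$ gives a stable orbit equivalence with compression constant $t$. By the Theorem, $t=1$ and some $\alpha\in GL(2,\mathbb Z)$ conjugates $\Gamma'$ to $\Gamma$. The converse is clear.

The Theorem also shows that $X^\Gamma\rtimes N(\Gamma)$ maps onto $\mathrm{Out}(\mathcal R_\Gamma)$. An affine map in the kernel agrees with an element of $\Gamma$ on a non-null set, hence everywhere. So the kernel is $\Gamma$. The formula for $\mathrm{Out}(M(\Gamma))$ follows from the uniqueness of the Cartan subalgebra and the description of the automorphisms preserving it in ([FM]). $\square$

For Corollary 2, we have to show that every realization of $M(\Gamma)^t$ as a group factor is of the kind described in Example 2. We use the comultiplication as in ([IPV]), together with a one-sided variant of the approximate containment in ([V2]).

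Let $P,B$ be von Neumann subalgebras of a separable II$_1$ factor $N$. Following (2.1 and 2.3 in [P3]), we write $P\prec B$ if the following equivalent conditions hold:

- A corner of $P$ can be intertwined into a corner of $B$ by a non-zero partial isometry of $N$.
- $L^2(\langle N,e_B\rangle)$ has a non-zero $P$-central vector.
- No sequence of unitaries $a_n\in P$ satisfies $\|E_B(xa_ny)\|_2\to0$ for all $x,y\in N$.

If $P\prec B$, then $B'\cap N\prec P'\cap N$ (3.5 in [V1]). If moreover both are Cartan subalgebras, they are unitarily conjugate (A.1 in [P1]).

We use two more results. By ([Ka]), $L(H)$ has a non-zero type I summand if and only if the subgroup $H_f$ of elements with finite conjugacy class has finite index in $H$ and has finite commutator subgroup. By (1.4 in [PV]), if $\Gamma$ is weakly amenable and bi-exact, $B$ is tracial and amenable, and $P\subset p(B\rtimes\Gamma)p$ is amenable, then either $P\prec B$ or the normalizer of $P$ generates an amenable algebra. This applies to all subgroups of $GL(2,\mathbb Z)$.

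**Proposition.** *Assume $N=M(\Gamma)^t=L(\Lambda)$, and let $A\subset N$ be the HT Cartan subalgebra. Then $A$ is unitarily conjugate to $L(H_0)$ for some normal abelian subgroup $H_0\subset\Lambda$.*

*Proof.* Let $(v_s)_{s\in\Lambda}$ be the canonical unitaries. For $S\subset\Lambda$, let $P_S$ be the projection of $L^2(N)$ onto $\ell^2(S)$. We write $(B)_1$ for the unit ball of an algebra $B$. Given a subgroup $\Sigma\subset\Lambda$, call a norm bounded set $\mathcal V\subset N$ *$\Sigma$-tight* if
$$\inf_{F\subset\Lambda\text{ finite}}\ \sup_{y\in\mathcal V}\|y-P_{F\Sigma}y\|_2=0.$$
Tightness is preserved by finite sums and by left multiplication by elements of $N$.

We first show that $A\prec L(\Sigma)$ if and only if $(A)_1$ is $\Sigma$-tight. Tightness clearly implies the third condition above. Conversely, assume $A\prec L(\Sigma)$. Then there is $w\ne0$ with $(A)_1w\subset w(L(\Sigma))_1$. So $(A)_1uw=u(A)_1w$ is tight for every unitary $u$ normalizing $A$. Since $A$ is regular, we get $x\in N$ with $\tau(x)=1$ and $(A)_1x$ tight.

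View $N$ as a corner of a group measure space factor of $\mathbb Z/d\mathbb Z\times\Gamma$. The Haagerup multipliers of this group give unital, trace preserving, completely positive maps $\Phi_n\to\mathrm{id}_N$. Each set $\Phi_n((N)_1)$ is uniformly approximated in $\|\cdot\|_2$ by finite sums $\sum_ix_i(A)_1$. Hence $\Phi_n((N)_1)x$ is tight.

Let $\varphi_n(s)=\tau(\Phi_n(v_s)v_s^*)$, choose $\delta>0$ with $\sqrt{2\delta}\,\|x\|\le\frac12$, and put $S_n=\{s:\mathrm{Re}\,\varphi_n(s)\ge1-\delta\}$. For $s\in S_n$ we have $\|v_sx-\Phi_n(v_s)x\|_2\le\frac12$. So there is a finite set $F_n$ with
$$\|v_sx-P_{F_n\Sigma}(v_sx)\|_2<1\qquad(s\in S_n).$$
The Fourier coefficient of $v_sx$ at $s$ is $1$, so $S_n\subset F_n\Sigma$. The $\varphi_n$ are positive definite and tend to $1$ pointwise. By the rigidity of $A\subset N$, their multipliers converge to the identity uniformly on $(A)_1$. Thus $\sup_{a\in(A)_1}\|a-P_{S_n}a\|_2\to0$, and $(A)_1$ is tight.

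Let $\mathcal S$ be the family of subgroups $\Sigma$ with $A\prec L(\Sigma)$. It is stable under conjugation and enlargement. By the tightness criterion, it is also stable under finite intersections and under passing to finite index subgroups. Therefore
$$H=\{s\in\Lambda:C_\Lambda(s)\in\mathcal S\}$$
is a normal subgroup of $\Lambda$, where $C_\Lambda$ denotes the centralizer.

We next show that $H\in\mathcal S$. Define $\Delta:N\to N\overline\otimes N$ by $\Delta(v_s)=v_s\otimes v_s$. The inclusion $\Delta(A)\subset N\overline\otimes N$ is rigid, and $N\overline\otimes N$ has the property H relative to $A\overline\otimes A$. By (Lemma 2 in [P2]), these two conditions imply $\Delta(A)\prec A\overline\otimes A$. Taking relative commutants,
$$A\overline\otimes A\prec\Delta(A)'\cap N\overline\otimes N.$$
As a $\Delta(N)$-bimodule, $\ell^2(\Lambda\times\Lambda)$ is the direct sum, over conjugacy classes, of the spaces $\ell^2(\{(a,b):ab^{-1}\text{ is conjugate to }s\})$. The summand of $s$ is isomorphic to $L^2(\langle N,e_{L(C_\Lambda(s))}\rangle)$, so it has no non-zero $A$-central vector unless $s\in H$. Hence
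$$A\otimes1\prec L(\Lambda_H),\qquad\text{where }\Lambda_H=\{(a,b):ab^{-1}\in H\}.$$
If $A\not\prec L(H)$, there are unitaries $a_n\in A$ with $\|P_{sH}a_n\|_2\to0$ for all $s$. Every two-sided translate of $\Lambda_H$ meets $\Lambda\times\{e\}$ in a single coset of $H$, so the unitaries $a_n\otimes1$ contradict the last display. Thus $H\in\mathcal S$.

If $F\subset H$ is finite, then $C_\Lambda(F)\in\mathcal S$. Taking relative commutants gives $L(\langle F\rangle)\prec A$. So $L(\langle F\rangle)$ has a type I summand, and $\langle F\rangle$ is amenable by ([Ka]). Thus $L(H)$ is amenable. It is regular in the non-amenable factor $N$, so ([PV]) gives $L(H)\prec M_d(\mathbb C)\otimes L^\infty(X)$. Hence $L(H)$ has a type I summand.

By ([Ka]), $H_0=H_f$ has finite index in $H$. Its commutator subgroup is finite and normal in the ICC group $\Lambda$, hence trivial. So $H_0$ is abelian and normal in $\Lambda$.

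Suppose $s\in\Lambda$ centralizes a finite index subgroup of $H_0$. Then $C_\Lambda(s)\in\mathcal S$, so $s\in H$. Moreover, $s$ has finite conjugacy class in $H$, so $s\in H_0$. Thus every element outside $H_0$ has infinitely many $H_0$-conjugates, and $L(H_0)$ is a Cartan subalgebra. Since $H_0\in\mathcal S$, it is unitarily conjugate to $A$. $\square$

*Proof of Corollary 2.* If $L(\Lambda)\simeq M(\Gamma)^t$, the Proposition gives a stable orbit equivalence, with compression constant $t$, between $\Lambda/H_0\curvearrowright\hat H_0$ and $\Gamma\curvearrowright X$. By the Theorem, $t=1$, $H_0\simeq\mathbb Z^2$ and $\Lambda/H_0\simeq\Gamma$, compatibly with the actions.

Conversely, the von Neumann algebra of any such extension is a crossed product of $L^\infty(X)$ by $\Gamma$, twisted by a 2-cocycle with values in $\mathcal U=\mathcal U(L^\infty(X))$. A finite subgroup $F\subset\Gamma$ acts freely on $X$, so $\mathcal U$ is a coinduced $F$-module and $\mathrm H^1(F,\mathcal U)=\mathrm H^2(F,\mathcal U)=0$. Since $\Gamma$ acts on a tree with finite stabilizers, the Mayer–Vietoris sequence gives $\mathrm H^2(\Gamma,\mathcal U)=0$. Thus $L(\Lambda)\simeq M(\Gamma)$.

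If $\Gamma$ is torsion free, then it is free and every extension splits.

For $SL(2,\mathbb Z)=C_4*_{C_2}C_6$, the groups $\mathrm H^2(C_n,\mathbb Z^2)$ vanish, and $\mathrm H^1(C_n,\mathbb Z^2)$ has order $4,2,1$ for $n=2,4,6$ respectively. The restriction from $C_4=\langle s\rangle$ to $C_2$ is induced by $1+s$ modulo 2, so it is injective. By Mayer–Vietoris, $\mathrm H^2(SL(2,\mathbb Z),\mathbb Z^2)$ has order 2. In both extensions, $\mathbb Z^2$ is the largest normal abelian subgroup. Hence the split and the non-split extension are not isomorphic. $\square$

**Remarks. 1°.** The Theorem fails for arbitrary, non-algebraic actions. Suppose $\Gamma$ is free and one of its free generators is hyperbolic. By Dye's theorem, that generator can be replaced by a copy of any ergodic transformation of a non-atomic space without changing its orbits. So $\mathcal R_\Gamma$ is generated by uncountably many non-conjugate actions of $\Gamma$.

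**2°.** Lemma 5 does not require the map to be an orbit equivalence. Let $\theta:X\to X$ be any nonsingular map with fibers of bounded size that sends $\Gamma$-orbits into $GL(2,\mathbb Z)$-orbits. The action $\Gamma\curvearrowright X$ is strongly ergodic, by Step 1 with $K=X$. So the lemma applies to $\kappa\circ\theta$, with $Y$ a point. It shows that $\theta$ is affine, in the chart $\kappa$, on each set of a countable measurable partition.

**3°.** Dimension 2 enters mainly through the proper action on triples in Lemma 1. It would be interesting to know whether the Theorem holds for $\Gamma\curvearrowright\mathbb T^n$, for every Zariski dense subgroup $\Gamma\subset SL(n,\mathbb Z)$.
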